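\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\gl}{\mathfrak{gl}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
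\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Tensor products for $\GL(N,\RR)$]{Tensor products of irreducible unitary representations of $\GL(N,\RR)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the direct integral decomposition, with all multiplicities, of the tensor product of any two irreducible unitary representations of $\GL(N,\RR)$. Unless one factor is a character, the tensor product is parabolically induced from an explicit irreducible representation and a tensor product of a special kind, which we call reduced. A reduced tensor product contains almost every tempered representation with the right central character infinitely often, except for four infinite families and two sporadic cases, which are multiplicity free.

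The most delicate family consists of two Speh or Stein complementary series representations of $\GL(2n,\RR)$. Its spectrum is that of the Shalika variety, cut down by triangle inequalities for two Speh representations, and enlarged by a non-tempered series for two complementary series with large parameters.
\end{abstract}

\maketitle

\section*{Introduction}

By Vogan's classification \cite{Vog86}, the irreducible unitary representations of $G_N=\GL(N,\RR)$ are parabolically induced from characters, Speh representations and their complementary series. Ditlevsen and Frahm \cite{DF25} recently decomposed Speh and Stein complementary series representations under the subgroup $G_{N-1}$. As they point out, the abstract form of that branching law also follows from the theory of adduced representations.

In this paper we solve the branching problem for the diagonal subgroup of $G_N\times G_N$: we decompose $\pi\otimes\pi'$ for \emph{all} irreducible unitary representations $\pi,\pi'$ of $G_N$. For $N=2$ this is the classical work of Puk\'anszky \cite{Puk61} and Repka \cite{Rep78}. For general $N$ the decomposition was, to our knowledge, unknown even for two representations induced from trivial characters of parabolic subgroups (see the introduction of \cite{BIK23}).

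We first reduce, by Mackey theory, to pairs in which neither representation is too small compared with the other. For most such pairs the multiplicities are ranks of convergent integrals of matrix coefficients, which we compute on a triple flag variety. The integrals can diverge when both factors are of the kind studied in \cite{DF25}, and this case requires separate methods.

\subsection*{The decomposition}

Write $\times$ for normalized parabolic induction. Let $D_p$ $(p\geq1)$ be the discrete series representation of $G_2$ with infinitesimal character $(\frac p2,-\frac p2)$, and let $c(s)=|\cdot|^s\times|\cdot|^{-s}$ $(0<s<\frac12)$ be the complementary series. Every irreducible unitary representation of $G_N$ is a product of \emph{blocks} $\sigma[k]$ (see Section~\ref{sec:dual}). Here $\sigma$ is a representation of $G_d$ with $d\in\{1,2,4\}$, and $\sigma[k]$ is a representation of $G_{dk}$. For instance, $\chi[k]=\chi\circ\det$, $D_p[k]$ is a Speh representation, and $c(s)[k]$ is Stein's complementary series. The \emph{type} of a representation is the partition of $N$ to which each block $\sigma[k]$ contributes $d$ parts equal to $k$.

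Let $\pi,\pi'$ have types $\lambda,\mu$ with largest parts $\lambda_1\geq\mu_1$. We exclude the trivial case $\lambda_1=N$, where $\pi$ is a character. The pair is called \emph{reduced} if $\lambda_1+\mu_1\leq N$.

\begin{thmalph}[see Section~\ref{sec:reduction}]\label{thm:A}
Suppose that the pair is not reduced, and put $m=N-\lambda_1$. Write $\pi=\chi[\lambda_1]\times\pi_0$ and $\pi'=\prod_i\sigma_i[k_i]$, and set
\[
\pi'_\sharp=\prod_{k_i>m}\sigma_i[k_i-m],\qquad \pi'_\flat=\prod_i\sigma_i[\min(k_i,m)],\qquad \pi_\flat=\chi[N_\flat-m]\times\pi_0,
\]
where $\pi'_\flat$ is a representation of $G_{N_\flat}$. Then $(\pi_\flat,\pi'_\flat)$ is reduced and
\[
\pi\otimes\pi'\simeq\chi\pi'_\sharp\times(\pi_\flat\otimes\pi'_\flat).
\]
\end{thmalph}

The map $\tau\mapsto\chi\pi'_\sharp\times\tau$ is injective and preserves irreducibility, so it remains to decompose reduced pairs. Let $\omega$ be the central character of $\pi\otimes\pi'$. Let $\Wh_\omega$ be the multiplicity-free direct integral, with respect to Plancherel measure, of the tempered representations with central character $\omega$. We call three representations of $G_2$ \emph{balanced} if they are twists of $D_p,D_q,D_j$ with $|p-q|<j<p+q$.

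\begin{thmalph}[see Propositions~\ref{prop:one}, \ref{prop:infinite} and \ref{prop:sporadic}]\label{thm:B}
Let $(\pi,\pi')$ be reduced and not both of type $(\frac N2,\frac N2)$. Up to interchanging the factors, one of the following holds.
\begin{enumerate}
\item The types are $(N-1,1)$ and $(1^N)$, or $(n,n)$ and $(n,n-1,1)$ with $n\geq3$, or $(n+1,n)$ and $(n,n,1)$ with $n\geq2$. Then $\pi\otimes\pi'\simeq\Wh_\omega$.
\item The types are $(2,2)$ and $(2,1,1)$, with $\pi'=\chi[2]\times\sigma$. Then $\pi\otimes\pi'$ is the part of $\Wh_\omega$ formed by those $\delta_1\times\delta_2$ for which $\sigma,\delta_1,\delta_2$ are not balanced.
\item The types are $(4,2)$ and $(2,2,2)$. Then $\pi\otimes\pi'$ is the part of $\Wh_\omega$ formed by those $\delta_1\times\delta_2\times\delta_3$ for which $\delta_1,\delta_2,\delta_3$ are not balanced.
\item In all other cases $\pi\otimes\pi'\simeq\infty\cdot\Wh_\omega$.
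\end{enumerate}
Here the $\delta_i$ are irreducible tempered representations of $G_2$.
\end{thmalph}

The remaining pairs are $\sigma[n],\sigma'[n]$, where $\sigma,\sigma'$ are infinite-dimensional irreducible unitary representations of $G_2$. Let $\eta=\omega_\sigma\omega_{\sigma'}$ be the product of their central characters. Let $\Sh_\eta^{(n)}$ be the multiplicity-free direct integral of the representations
\begin{equation}\label{eq:Sh}\tag{$*$}
\delta_1\times\cdots\times\delta_r\times(\rho_1\times\eta\rho_1^\vee)\times\cdots\times(\rho_h\times\eta\rho_h^\vee)
\end{equation}
of $G_{2n}$. Here the $\delta_i$ are distinct discrete series representations of $G_2$ with central character $\eta$. The $\rho_i$ are unitary characters of $G_1$ or discrete series representations of $G_2$, and the measure is Lebesgue measure in their unramified twists.

\begin{thmalph}[see Propositions~\ref{prop:compare}, \ref{prop:speh} and \ref{prop:stein}]\label{thm:C}
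Let $\chi,\chi'$ denote unitary characters.
\begin{enumerate}
\item If $\sigma=\chi D_p$ and $\sigma'=\chi'D_q$, then $\sigma[n]\otimes\sigma'[n]$ is the part of $\Sh^{(n)}_\eta$ on which no triple $\sigma,\sigma',\delta_i$ is balanced.
\item If $\sigma=\chi c(s)$ and $\sigma'=\chi'c(t)$ with $s+t>\frac12$, then
\[
\sigma[n]\otimes\sigma'[n]\simeq\Sh_\eta^{(n)}\oplus\big(\chi\chi'c(s+t-\tfrac12)\times\Sh_\eta^{(n-1)}\big).
\]
\item In all other cases $\sigma[n]\otimes\sigma'[n]\simeq\Sh^{(n)}_\eta$.
\end{enumerate}
\end{thmalph}

These theorems give the measure class and the multiplicity function of every tensor product. We do not compute inversion formulas for individual vectors.

\subsection*{Relation to other work}

Venkatesh \cite{Ven05} determined the type of the representations occurring in a tensor product for general linear groups. Benoist, Inoue and Kobayashi \cite{BIK23} decided when a tensor product of unitary degenerate series is tempered. Two degenerate series attached to opposite maximal parabolic subgroups lead to a symmetric space, see \cite{vDM99} for the case of rank one. Results for groups of real rank one can be found in \cite{AL25,Zha14}. Neretin \cite[Section~6.1]{Ner08} posed the analogue of the problem solved by Theorem~\ref{thm:C} for the Stein--Sahi representations of $\mathrm U(n,n)$.

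The types in Theorem~\ref{thm:B}(1)--(3) form Simpson's list of rigid triples \cite{Sim92}, see also \cite{MWZ99}. By Prasad \cite{Pra90}, a triple is balanced exactly when its root number is $-1$. The rules in (2) and (3) are unitary counterparts of Wan's reduction of the real Ginzburg--Rallis model to Prasad's theorem \cite{Wan19}. Other borrowed ideas are credited where they are used.

\subsection*{Notation}

We put $\NN=\{0,1,\dots\}$ and $M_n=\RR^{n\times n}$, and fix a non-trivial unitary character $\psi$ of $\RR$. The center of $G=G_N$ is $Z$, and $P_{a,b,\dots}$ is the block upper triangular subgroup with diagonal blocks of sizes $a,b,\dots$. All induction is normalized. We write $\chi\pi$ for the twist of $\pi$ by $\chi\circ\det$, and $\pi^\infty$ for the smooth vectors. A statement about the constituents of a direct integral refers to almost all of them.

\section{Unitary representations and degenerate series}

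In this section we collect the known results that we use, and estimate the matrix coefficients of a reduced pair.

\subsection{The unitary dual}\label{sec:dual}

Let $\sigma$ be a unitary character, or a unitary twist of $D_p$, of $c(s)$, or of $|\cdot|^sD_p\times|\cdot|^{-s}D_p$ with $0<s<\frac12$. The block $\sigma[k]$ is the Langlands quotient of
\[
|\cdot|^{\frac{k-1}2}\sigma\times|\cdot|^{\frac{k-3}2}\sigma\times\cdots\times|\cdot|^{-\frac{k-1}2}\sigma .
\]
In the last case it equals $|\cdot|^sD_p[k]\times|\cdot|^{-s}D_p[k]$. Products of blocks are irreducible and independent of the order, and each irreducible unitary representation is such a product in a unique way \cite{Vog86}. We extend the notation by $(\sigma_1\times\sigma_2)[k]=\sigma_1[k]\times\sigma_2[k]$, and put $D_0=\sgn\times1$.

\subsection{Degenerate series of $\GL(2n,\RR)$}

Let $J(s,\varepsilon)$ be the space of smooth functions on the $2n\times n$ matrices of rank $n$ with the following homogeneity and action:
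\[
f(Xh)=\sgn(\det h)^\varepsilon|\det h|^{-2s-n}f(X),\qquad (gf)(X)=|\det g|^{-s-\frac n2}f(g^{-1}X).
\]
Its elements are sections of a line bundle on the Grassmannian $\Gr=\Gr(n,2n)$, and it is dual to $J(-s,\varepsilon)$. Let $S\subseteq P_{n,n}$ be the Shalika subgroup, consisting of the matrices $\left(\begin{smallmatrix}h&hz\\&h\end{smallmatrix}\right)$. Write $\eta\psi$ for its character $\eta(\det h)\psi(\tr z)$. We use the following facts \cite{Ste67,SS90,Sah95}.

\begin{enumerate}
\item[(J1)] $c(s)[n]^\infty=J(\pm s,0)$, and $D_p[n]^\infty\subseteq J(\frac p2,p+1)$ for $p\geq0$. This subrepresentation is isomorphic to its twist by $\sgn$. It has Gelfand--Kirillov dimension $n^2$, and the quotient by it has smaller dimension. It is the image of the intertwining differential operator $\det(\partial)^p$, defined on a twist of $J(-\frac p2,p+1)$.
\item[(J2)] Let $\sigma[n]^\infty\subseteq J(s,\varepsilon)$ be one of these realizations, and let $\widehat f$ be the Fourier transform of $z\mapsto f\binom z1$ on $M_n$. Then $\kappa f(\xi)=|\det\xi|^{-s}\widehat f(\xi)$ extends to a unitary map onto $L^2(M_n)$. It identifies $\sigma[n]|_{P_{n,n}}$ with $\Ind_S^{P_{n,n}}(\omega_\sigma\psi)$.
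\end{enumerate}
The last equivalence also holds for unitary principal series $\sigma$, by the ordinary Fourier transform.

\subsection{Two Plancherel theorems}

The Whittaker Plancherel theorem \cite[Chapter~15]{Wal92} identifies $\Wh_\omega$ with the representation induced from $\omega$ and a non-degenerate character of a maximal unipotent subgroup. Similarly,
\begin{equation}\label{eq:Shalika}
\Ind_S^{G_{2n}}(\eta\psi)\simeq\Ind_{G_n\times G_n}^{G_{2n}}(\eta[n]\boxtimes1)\simeq\Sh^{(n)}_\eta .
\end{equation}
The first equivalence is a Fourier transform. The second is a special case of the Plancherel theorem for reductive symmetric spaces \cite{Del98,BS05}, since after a twist $\eta\in\{1,\sgn\}$. The Levi quotients occurring in that theorem are products of group cases with one space $G_{2r}/(G_r\times G_r)$. The group cases contribute the factors $\rho_i\times\eta\rho_i^\vee$ in \eqref{eq:Sh}. The last space contributes its discrete series $\delta_1\times\cdots\times\delta_r$ (see \cite{OM84} and \cite[case~1]{MR19}).

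\subsection{Decay of matrix coefficients}

Let $\Lambda(\pi)\in\RR^N$ list the real parts of the Langlands exponents of $\pi$ in decreasing order, and let $\rho=(\frac{N-1}2,\dots,\frac{1-N}2)$. Smooth matrix coefficients of $\pi$ are bounded by a multiple of the spherical function $\varphi_{\Lambda(\pi)}$. On the positive Weyl chamber, $\varphi_\Lambda(a)$ is comparable to $a^{\Lambda-\rho}$ times a polynomial in $\log a$, and the polynomial is constant if $\Lambda$ is regular (see \cite[Theorems~B and 2.5]{Cow23}). We put $\Xi=\varphi_0$ and write $S_r$ for the sum of the first $r$ coordinates.

\begin{lemma}\label{lem:decay}
Under the assumptions of Theorem~\ref{thm:B} we have $\varphi_{\Lambda(\pi)}\varphi_{\Lambda(\pi')}=O(\Xi^{1+\epsilon})$ for some $\epsilon>0$.
\end{lemma}

\begin{proof}
We must show that $2S_r(\Lambda(\pi))+2S_r(\Lambda(\pi'))<r(N-r)$ for $0<r<N$. The left side is a convex function of the complementary series parameters, and is even in each of them. So it suffices to prove the strict inequality when they all equal $0$, and the weak inequality when they all equal $\frac12$.

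At $0$, the number $2S_r(\Lambda(\pi))$ is the maximum of $\sum r_i(\lambda_i-r_i)$ over $0\le r_i\le\lambda_i$ with $\sum r_i=r$. By concavity of $\theta(1-\theta)$ this is at most $\lambda_1r(N-r)/N$, with equality only if all parts of $\lambda$ are equal. This gives the strict inequality.

At $\frac12$ we get the exponents of two unitary degenerate series, in whose types each pair $(k,k)$ from a complementary series is replaced by $(k+1,k-1)$. Their largest parts have sum at most $N+1$, because the sum $N+2$ would force $\lambda=\mu=(\frac N2,\frac N2)$. By \cite[Theorem~1.2]{BIK23}, this bound on the sum is equivalent to temperedness of their tensor product. This gives the weak inequality.
\end{proof}

\begin{lemma}\label{lem:cowling}
Let $\Lambda$ be decreasing with $\Lambda_i=-\Lambda_{N+1-i}$. Suppose that a unitary representation with a central character has a dense set of vectors $v$ with $\langle gv,v\rangle=O(\varphi_\Lambda(g))$. Then the representation and its constituents $\tau$ satisfy
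\[
|\langle gv,v'\rangle|\leq\|v\|'\|v'\|'\varphi_\Lambda(g)
\]
for a fixed $\mathrm O(N)$-Sobolev norm $\|\cdot\|'$. Moreover $S_r(\Lambda(\tau))\leq S_r(\Lambda)$ for all $r$.
\end{lemma}

\begin{proof}
Cowling \cite{Cow23} defines a submultiplicative $*$-norm $\|f\|_{(\Lambda)}\geq\int|f|\varphi_\Lambda$ on test functions on $\mathrm{SL}(N,\RR)$. The hypothesis gives $\langle(f^**f)^{*k}v,v\rangle\leq C_v\|f\|_{(\Lambda)}^{2k}$ for all $k$. Hence the operator norm of $f$ is at most $\|f\|_{(\Lambda)}$. This is dual to the condition in \cite[Theorems~A and B]{Cow23}, and those theorems give the uniform estimate. The last claim follows from Langlands' limit formula for matrix coefficients \cite[Chapter~VII]{Kna86}.
\end{proof}

\section{Restriction to maximal parabolic subgroups}

In this section we extend the description of adduced representations from $P_{N-1,1}$ to $P_{N-m,m}$. We then deduce Theorem~\ref{thm:A} and Theorem~\ref{thm:B}(1).

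\subsection{The restriction of a block}

For $b\geq m$, the characters of the unipotent radical of $P_{b,m}$ correspond to linear maps $\RR^b\to\RR^m$. The surjective maps form one orbit, whose stabilizer in the Levi factor is $P_{b-m,m}$. Mackey's theory gives an equivalence $\Phi_m$ from the unitary representations of $P_{b-m,m}$ to those of $P_{b,m}$ whose spectrum is concentrated on this orbit. The same holds for the subgroups $P_{b-m,m-1,1}$ and $P_{b,m-1,1}$, compatibly with restriction.

For representations $\alpha$ of $G_a$ and $\gamma$ of $P_{b,m}$, put $\alpha\times\gamma=\Ind_{P_{a,b,m}}^{P_{a+b,m}}(\alpha\boxtimes\gamma)$. Induction in stages gives $\alpha\times\Phi_m\gamma\simeq\Phi_m(\alpha\times\gamma)$. For a representation $\pi_0$ of $G_b$, the open orbit and a Fourier transform give
\[
(\chi[m]\times\pi_0)|_{P_{b,m}}\simeq\Ind_{G_b\times G_m}^{P_{b,m}}(\pi_0\boxtimes\chi[m])\simeq\Phi_m\big(\pi_0|_{P_{b-m,m}}\otimes(1\boxtimes\chi[m])\big).
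\]
Hence every unitary principal series representation $\sigma_0$ of $G_d$ satisfies
\begin{equation}\label{eq:principal}
\sigma_0[m]|_{P_{dm-m,m}}\simeq\Phi_m^{d-1}(\omega_{\sigma_0}[m]).
\end{equation}

The theorem on adduced representations \cite{Sah89,Sah90,SS90,AGS15} says the following. If the type of $\pi=\prod\sigma_i[k_i]$ has $d$ parts, then
\begin{equation}\label{eq:adduced}
\pi|_{P_{N-1,1}}\simeq\Phi_1^{d-1}\Big(\prod\sigma_i[k_i-1]\boxtimes\prod\omega_{\sigma_i}\Big).
\end{equation}

\begin{lemma}\label{lem:kirillov}
Let $\sigma$ be a generic irreducible unitary representation of $G_d$, and put $K_m=\Phi_m^{d-1}(\omega_\sigma[m])$. For $1\leq m\leq k$,
\[
\sigma[k]|_{P_{dk-m,m}}\simeq\sigma[k-m]\times K_m .
\]
\end{lemma}

\begin{proof}
The case $m=1$ is \eqref{eq:adduced}, and we use induction on $m$. Let $P'=P_{dk-m,m-1,1}$, the stabilizer of a flag $A\subset A_1\subset\RR^{dk}$. We first prove the equivalence on $P'$.

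By the case $m=1$, $\sigma[k]$ is realized on sections over the subspaces $E_1\subseteq A_1$ of dimension $d(k-1)$, with fiber $\sigma[k-1]\boxtimes K_1$. The group $P'$ has the open orbit $E_1+A=A_1$, and the stabilizer of $E_1$ acts on $E_1$ through $P_{d(k-1)-m+1,m-1}$. We apply the induction hypothesis to the fiber. This realizes $\sigma[k]|_{P'}$ on sections over the pairs $(E_0,E_1)$ with $E_0\subseteq A\cap E_1$ and $\dim E_0=d(k-m)$. The fiber is now $\sigma[k-m]\boxtimes K_{m-1}\boxtimes K_1$.

Integrating first over $E_1$, we get $\sigma[k]|_{P'}\simeq\sigma[k-m]\times R$. Here the representation $R$ of $P_{dm-m,m-1,1}$ depends only on $d$, $m$ and $\omega_\sigma$. Taking $k=m$ and a principal series representation with the same central character, \eqref{eq:principal} shows that $R$ is the restriction of $K_m$.

Thus $\sigma[k]$ agrees on $P'$ with $\Phi_m^{d-1}(\sigma[k-m]\boxtimes\omega_\sigma[m])$. Applying Mackey's theorem $d-1$ times gives $\sigma[k]|_{P_{dk-m,m}}\simeq\Phi_m^{d-1}\gamma$, where $\gamma$ agrees with $\sigma[k-m]\boxtimes\omega_\sigma[m]$ on $P_{d(k-m),m-1,1}$. By Schur's lemma $G_m$ acts in $\gamma$ by a character, which must be $\omega_\sigma[m]$.
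\end{proof}

\subsection{Reduction to reduced pairs}\label{sec:reduction}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Since $\lambda_1>\frac N2$, the part $\lambda_1$ does come from a character. With $P=P_{N-m,m}$ we have
\begin{equation}\label{eq:mackey}
\pi\otimes\pi'\simeq\Ind_P^G\big((\chi[N-m]\boxtimes\pi_0)\otimes\pi'|_P\big).
\end{equation}
Write $\pi'=\sigma[k]\times\pi_0'$ with $k\geq m$. Then $\pi'|_P$ is induced from the stabilizer in $P$ of a generic subspace of dimension $dk$. This stabilizer acts on the subspace through $P_{dk-m,m}$. Lemma~\ref{lem:kirillov} and induction in stages give
\begin{equation}\label{eq:cut}
\pi'|_P\simeq\sigma[k-m]\times\big((\sigma[m]\times\pi_0')|_{P_{N-m-d(k-m),m}}\big),
\end{equation}
and the second factor depends on $\sigma$ only through $\omega_\sigma$. Inserting this in \eqref{eq:mackey} yields
\[
\pi\otimes\pi'\simeq\chi\sigma[k-m]\times\Big(\big(\chi[N-m-d(k-m)]\times\pi_0\big)\otimes\big(\sigma[m]\times\pi_0'\big)\Big).
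\]
Repeating this for every block with $k_i>m$ proves the formula. Finally, $\mu_1>m$ and $N-\mu_1\geq m$ imply $N_\flat\geq2m$. So the largest parts of the new types are $N_\flat-m$ and $m$, and the new pair is reduced.
\end{proof}

\subsection{Three multiplicity-free families}

\begin{proposition}\label{prop:one}
In case (1) of Theorem~\ref{thm:B} we have $\pi\otimes\pi'\simeq\Wh_\omega$.
\end{proposition}

\begin{proof}
One factor has the form $\alpha\times\chi$ with a character $\chi$ of $G_1$. Call the other factor $\beta$. Since $\Wh_\omega$ is induced from $\Phi_1^{N-1}(\omega)$, it suffices to show that $(\alpha\boxtimes\chi)\otimes\beta|_{P_{N-1,1}}\simeq\Phi_1^{N-1}(\omega)$.

If $\alpha$ is a character and $\beta$ has type $(1^N)$, this follows from \eqref{eq:adduced}. In the other two families, the types of $\alpha$ and $\beta$ each have two parts differing by at most one. Then \eqref{eq:adduced} reads $\beta|_{P_{N-1,1}}\simeq\Phi_1(\beta^-\boxtimes\chi')$, so
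\[
(\alpha\boxtimes\chi)\otimes\beta|_{P_{N-1,1}}\simeq\Phi_1\big((\beta^-\boxtimes\chi\chi')\otimes\alpha|_{P_{N-2,1}}\big).
\]
The argument of $\Phi_1$ has the same form as the left side, with $N-1$ in place of $N$. We descend to $N=2$, which belongs to the first case.
\end{proof}

\section{Two representations of type $(n,n)$}

This section proves Theorem~\ref{thm:C}. Put $\cV=\sigma[n]\otimes\sigma'[n]$, and let $\cD$ be the algebraic tensor product of the spaces of smooth vectors. Being invariant and dense, $\cD$ is dense in $\cV^\infty$ \cite{Pou72}.

If $\sigma'$ is a principal series representation, then $\sigma'[n]$ is induced from a character of $P_{n,n}$. In this case (J2) and \eqref{eq:Shalika} give $\cV\simeq\Sh_\eta^{(n)}$. After twisting, we may therefore assume that each of $\sigma,\sigma'$ is some $c(s)$ or $D_p$.

The exponents of $c(s)[n]$ are $\Lambda_s=(\frac{n-1}2+s,\frac{n-1}2-s,\frac{n-3}2+s,\dots)$, and those of $D_p[n]$ are $\Lambda_0$. We have
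\begin{equation}\label{eq:exponents}
\Lambda_s+\Lambda_t-\rho=(x,-x,\dots,x,-x),\qquad x=s+t-\tfrac12 .
\end{equation}
By \cite{CHH88}, $\cV$ is therefore tempered unless $\sigma=c(s)$, $\sigma'=c(t)$ and $x>0$.

\subsection{Shift operators}

View elements of $J(s,\varepsilon)\widehat\otimes J(t,\varepsilon')$ as functions of the square matrix $(X|X')$. Let $\Delta$ be multiplication by $\det(X|X')$, and let $\Omega=\det(\partial_{(X|X')})$ be Cayley's operator. Closely related operators appear in \cite{Cle17}.

The operator $\Delta$ lowers $s$ and $t$ by $\frac12$ and changes both parities, while $\Omega$ does the opposite. Both are equivariant up to a twist by $\sgn$. Let $C(z)$ be the central element of $U(\gl_{2n})$ that acts by $\prod_i(z-\nu_i)$ at infinitesimal character $\nu$. Capelli's identity \cite{HU91} gives
\begin{equation}\label{eq:capelli}
\Omega\Delta=C(\tfrac12-s-t),\qquad\Delta\Omega=C(\tfrac12-s-t),
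\end{equation}
on the spaces with parameters $(s,t)$ and $(s-\frac12,t-\frac12)$, respectively.

\subsection{Comparison with the Shalika variety}

Let $\sigma'=c(t)$. Let $\sigma=c(s)$, or $\sigma=D_p$ and $s=\frac p2$. The embeddings into $J(s,\varepsilon)$ and $J(t,0)$ realize $\cV$ as a space of distribution sections of bounded order on $\Gr\times\Gr$. Let $\cW\subseteq\cV$ be the closed subspace of those that vanish on the open orbit $\cO=\{\det(X|X')\neq0\}$.

\begin{proposition}\label{prop:compare}
We have $\cV\simeq\Sh^{(n)}_\eta\oplus\cW$. The infinitesimal character of each constituent of $\cW$ has a coordinate in $\frac12-s-t+\NN$. Moreover $\cW=0$ unless $\sigma=c(s)$ and $s+t>\frac12$.
\end{proposition}

\begin{proof}
Put $P=P_{n,n}$. Since $s-t>-\frac12$, the inverse Fourier transform of $|\det\xi|^{s-t}\phi(\xi)$ defines a continuous injection of $L^2(M_n)$ into the distributions on the open $P$-orbit in $\Gr$. By (J2) it is $P$-equivariant if the target is twisted by the character inducing $J(t,0)$. The set $\cO$ fibers over the second factor $G/P$, with this orbit as fiber. Induction therefore gives a continuous injective $G$-map $R$ from $\Ind_S^G(\eta\psi)$ to the distribution sections on $\cO$.

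For $f\otimes f'\in\cD$ we have $(f\otimes f')|_\cO=RF$, where
\[
F(g)=f'\big(g\tbinom10\big)\,|\det\xi|^t\kappa(g^{-1}f).
\]
This section is square integrable, because multiplication by polynomials preserves $\kappa(\sigma[n]^\infty)$. The span of these sections is stable under $C^\infty(G/P)$ and dense in each fiber, so it is dense. Hence $\{(T,F):T|_\cO=RF\}$ is the graph of a closed intertwining operator with dense domain, dense range and kernel $\cW$. Its polar decomposition proves the first claim.

Some power $\Delta^j$ annihilates $\cW$. By \eqref{eq:capelli}, so does $\prod_{i<j}C(i+\frac12-s-t)$, which proves the second claim. The real coordinates of a tempered infinitesimal character lie in $\frac12\ZZ$. So $\cW=0$ if $\sigma=D_p$ or $s+t<\frac12$.

It remains to treat $s+t=\frac12$. Any two points of $\Gr$ lie in a common big cell. So it suffices to show that each $T\in\cW$ annihilates every $f\in C_c^\infty(M_n\times M_n)$. By (J2), $T$ is continuous for the norm
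\[
\|f\|^2=\int|\widehat f(\xi,\xi')|^2|\det\xi|^{2s}|\det\xi'|^{2t}\,d\xi\,d\xi' .
\]
Take $\theta\in C_c^\infty(\RR)$ equal to $1$ near $0$, and put $f_L=f\cdot\theta(L\det(z-z'))$. Then $T(f)=T(f_L)$.

The support of $f_L$ has measure $O(L^{-1})$. By Cayley's identity, a minor of $\partial_z$ applied to $\theta(L\det z)$ gives $L$ times the complementary minor of $z$ times a bounded function. Hence $\det(\partial_z)f_L$ and $\det(\partial_{z'})f_L$ are $O(L)$, and H\"older's inequality gives
\[
\|f_L\|\leq C\|f_L\|_2^{1/2}\,\|\det(\partial_z)f_L\|_2^s\,\|\det(\partial_{z'})f_L\|_2^t=O(1).
\]
Since also $\|f_L\|_2\to0$, the functions $f_L$ tend weakly to zero for $\|\cdot\|$. Thus $T(f)=0$.
\end{proof}

\subsection{Estimates on a unipotent radical}

The following estimates will be used twice to exclude constituents. Let $n\geq2$ and $Q=P_{2,2n-2}$. Write its unipotent radical as $U=\{u(Y):Y\in\RR^{2\times(2n-2)}\}$, with Lie algebra $\fu$ and opposite group $\overline U$. Put $a_r=\diag(r,r,1,\dots,1)$ for $0<r<1$. For a vector $v$ and $\phi\in C_c^\infty(U)$ set
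\[
v_r=r^{2-2n}\int_U\phi(u)\,ua_rv\,du .
\]
In a unitary representation, a change of variables gives
\begin{equation}\label{eq:norm}
\|v_r\|^2\leq C\int_{|Y|\leq C/r}|\langle u(Y)v,v\rangle|\,dY .
\end{equation}
Let $y_1-1\geq y_2-1$ be the singular values of $Y$. The singular values of $u(Y)$ are comparable to $y_1,y_2,1,\dots,1,y_2^{-1},y_1^{-1}$. The radial part of $dY$ is at most $Cy_1^{2n-2}y_2^{2n-4}dy_1dy_2$. So, up to a power of $\log(2y_1)$,
\begin{equation}\label{eq:radial}
(\varphi_{\Lambda_s}\varphi_{\Lambda_t})(u(Y))\,dY\leq C\Big(\frac{y_1}{y_2}\Big)^{2s+2t-1}\frac{dy_1\,dy_2}{y_1y_2}\qquad(0\leq s,t<\tfrac12).
\end{equation}

\begin{lemma}\label{lem:evaluation}
Let $F$ be a smooth vector in a representation induced from $Q$, where $a_r$ acts on the inducing space by $r^{-\gamma}$. Suppose that for each $\phi$ in an approximate identity, $r^\gamma F_r\to0$ weakly along a sequence $r\to0$. Then $F(e)=0$.
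\end{lemma}

\begin{proof}
On $\overline U$, the section $r^{\gamma+2-2n}a_rF$ converges locally uniformly to the constant $F(e)$. Let $F'$ be a smooth section of the dual bundle with compact support in the big cell. If $\phi$ has small support, then $F'_\phi=\int\phi(u)u^{-1}F'du$ also has compact support there. Hence
\[
0=\lim r^\gamma\langle F_r,F'\rangle=\Big\langle F(e),\int_{\overline U}F'_\phi\Big\rangle .
\]
Letting $\phi$ tend to the Dirac measure gives $\langle F(e),\int_{\overline U}F'\rangle=0$ for all $F'$.
\end{proof}

\subsection{Two Speh representations}

Put $\cV_{p,q}=D_p[n]\otimes D_q[n]$.

\begin{lemma}\label{lem:descent}
Let $p,q\geq1$ and $j=p+q-1$. Then the constituents of $\cV_{p,q}$ with a factor $D_j$ form a null set.
\end{lemma}

\begin{proof}
There is no non-zero $\mathfrak{sl}_2$-map $D_p\otimes D_q\to D_j$ of Harish-Chandra modules. Indeed, each module is the sum of a lowest and a highest weight module, and in a trilinear form two of the three summands are of the same kind. Their lowest or highest weights then force the third parameter to exceed the sum of the other two, which is impossible here. This settles $n=1$.

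Let $n\geq2$, and suppose that $\cV_{p,q}$ has a non-zero summand $D_j\times\Theta$. Smooth vectors of this summand are smooth sections \cite{Pou72}. So projection followed by evaluation at $e$ gives a $Q$-map $\ell$ on $\cV^\infty_{p,q}$, which is non-zero on $\cD$. We show that $\ell$ produces a map $D_p\otimes D_q\to D_j$.

First we claim that $\ell(w)=0$ for $w=Y_0v\otimes v'$, where $v,v'$ are smooth and $Y_0\in\fu$. If $Y$ has rank two, we can write $Y_0=YH$ with $H\in\gl_{2n-2}$ of norm $O((y_2-1)^{-1})$. Then $Y_0=\pm(\Ad(u(Y))^{-1}H-H)$. Moving the first term to the other side of the inner product shows that the matrix coefficient of $Y_0v$ at $u(Y)$ gains a factor $y_2^{-1}$. By \eqref{eq:norm} and \eqref{eq:radial} with $s=t=0$, the vectors $w_r$ are therefore bounded.

Since $\Ad(a_r)Y_0=rY_0$ and $\varphi_{\Lambda_0}(a_r)=O(r^{n-1}|\log r|^C)$, the inner product of $w_r$ with any vector of $\cD$ tends to zero. So $w_r\to0$ weakly, and Lemma~\ref{lem:evaluation} proves the claim.

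As $\ell$ is $\fu$-invariant, it factors through the tensor product of the $\fu$-coinvariants of the two Harish-Chandra modules. These have finite length over the Levi factor. Hence they have irreducible $G_2$-subquotients $\gamma,\gamma'$ with a non-zero map $\gamma\otimes\gamma'\to|\cdot|^{n-1}D_j$. It remains to show that $\gamma$ and $\gamma'$ are twists of $D_p$ and $D_q$.

Let $(\nu_1,\nu_2)$ be a weight of the unnormalized Jacquet module of $\gamma$ or $\gamma'$. It extends to a weight of the form ``leading exponent plus a sum of positive roots'' of the Speh representation \cite{CM82}. The bound by $\varphi_{\Lambda_0}$ thus gives
\[
\operatorname{Re}\nu_1\geq\tfrac n2,\qquad\operatorname{Re}(\nu_1+\nu_2)\geq n-1 .
\]
The central character of the target forces equality in the second inequality. Therefore $\operatorname{Re}(\nu_1-\nu_2)\geq1$, so $\gamma$ and $\gamma'$ are tempered up to a twist.

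A direct computation shows that on $J(s,\varepsilon)$ the matrix $\mathsf E=(E_{ik})$ of generators of $\gl_{2n}$ satisfies a quadratic equation whose roots differ by $2s$. In the upper left $2\times2$ block of $\mathsf E^2$, the terms $E_{ik}E_{kl}$ with $k>2$ act by zero on coinvariants. So the matrix of generators of $\gl_2$ satisfies the same equation on $\gamma$. As $\gamma$ is not one-dimensional, this equation is its characteristic identity. Hence $\gamma$ has the $\mathfrak{sl}_2$-infinitesimal character of $D_p$. Being tempered up to a twist, it is a twist of $D_p$. The same argument applies to $\gamma'$.
\end{proof}

\begin{proposition}\label{prop:speh}
$\cV_{p,q}$ is the part of $\Sh^{(n)}_\eta$ without factors $D_j$, $|p-q|<j<p+q$.
\end{proposition}

\begin{proof}
Let $p,q\geq1$. The Laplace expansion writes $\Delta$ and $\Omega$ as finite sums of tensor products of minors. These minors are the components of intertwining maps $J(\frac p2,p+1)\otimes F\to J(\frac{p-1}2,p)$ and $J(\frac{p-1}2,p)\otimes F^*\to J(\frac p2,p+1)$, with $F$ finite-dimensional, and similarly for $q$. By (J1) and comparison of Gelfand--Kirillov dimensions, they preserve the Speh subrepresentations. By the Casselman--Wallach theorem they have adjoints preserving smooth vectors.

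Thus $\Delta$ and $\Omega$ are closable intertwining operators between $\cV=\cV_{p,q}$ and $\cV'=\cV_{p-1,q-1}$. Both they and their adjoints map $\cD$ and its analogue $\cD'$ to each other. The twist by $\sgn$ is harmless by (J1).

Put $j=p+q-1$, and let $\cV_0,\cV_0'$ be the spectral subspaces on which $C=C(-\frac j2)$ vanishes. By \eqref{eq:capelli}, the kernel of the closure of $\Delta$ is orthogonal to $C^*\cD$, so it lies in $\cV_0$. The range contains $C\cD'$, which is dense in $\cV'\ominus\cV'_0$. Polar decomposition gives $\cV\ominus\cV_0\simeq\cV'\ominus\cV_0'$.

A tempered representation is annihilated by $C$ exactly when it has a factor $D_j$. So $\cV_0=0$ by Lemma~\ref{lem:descent}, and $\cV_{p,q}$ is the part of $\cV_{p-1,q-1}$ without a factor $D_{p+q-1}$. For $p\geq q$ we iterate down to $\cV_{p-q,0}\simeq\Sh^{(n)}_\eta$. The factors removed are $D_{p+q-1},D_{p+q-3},\dots,D_{p-q+1}$. The $D_j$ with $j\equiv p+q\pmod 2$ do not have central character $\eta$, so they occur only on a null set.
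\end{proof}

\subsection{Two complementary series representations}

The additional summand will be identified by restricting sections to a smaller Grassmannian. For groups of rank one, discrete components are constructed by such restriction maps in \cite{Zha14}.

\begin{proposition}\label{prop:stein}
If $\sigma=c(s)$, $\sigma'=c(t)$ and $x=s+t-\frac12>0$, then $\cW\simeq c(x)\times\Sh_1^{(n-1)}$.
\end{proposition}

\begin{proof}
We now view $\cV$ as the completion of $J(-s,0)\widehat\otimes J(-t,0)$.

\emph{Step 1: the possible constituents.}
By \eqref{eq:exponents}, Lemma~\ref{lem:cowling} applies with $\Lambda=(x,0,\dots,0,-x)$. So the positive exponents of a constituent $\tau$ of $\cW$ have sum at most $x<\frac12$. By Proposition~\ref{prop:compare}, its infinitesimal character has a coordinate in $\NN-x$. The classification leaves two possibilities:
\begin{enumerate}
\item[(a)] $\tau=\chi c(x)\times\tau_0$, with $\chi\in\{1,\sgn\}$ and $\tau_0$ tempered;
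\item[(b)] $\tau$ has a block $|\cdot|^yD_j\times|\cdot|^{-y}D_j$ with $y=\frac12-x$ and $2y\leq x$.
\end{enumerate}
In case (b) we have $n\geq2$ and $\frac13\leq x<\frac12$, so $2x\notin\frac12\ZZ$.

\emph{Step 2: case (b) does not occur.}
By nuclearity, for almost every $\tau$ the spectral decomposition gives a non-zero continuous $G$-map $v\mapsto v_\tau$ from $J(-s,0)\widehat\otimes J(-t,0)$ to $\tau^\infty$. In case (b), realize $\tau^\infty$ as induced from $Q$ with $|\cdot|^{-y}D_j$ on the factor $G_2$. Then $a_r$ acts on the inducing space by $r^{-2y}$.

Let $\mathsf p(X)$ be a maximal minor of $X$ that avoids the first two rows. It is $U$-invariant. Consider $v=\mathsf pf\otimes f'$ with $f\in J(\frac12-s,1)$ and $f'\in J(-t,0)$. Since $u(\mathsf pf)=\mathsf p\cdot uf$, the matrix coefficient of $v$ on $U$ is $O(\varphi_{\Lambda_{1/2-s}}\varphi_{\Lambda_t})$. By \eqref{eq:norm} and \eqref{eq:radial},
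\[
\|v_r\|=O(r^{-|s-t|}|\log r|^C).
\]
Now $|s-t|<2-2s-2t=2y$, so $\sum\|r^{2y}v_r\|^2$ converges when summed over $r=2^{-i}$. Hence $r^{2y}(v_\tau)_r\to0$ along this sequence for almost all $\tau$, and Lemma~\ref{lem:evaluation} gives $v_\tau(e)=0$. By separability, this holds for all such $v$ outside a single null set. The same argument applies to the second tensor factor.

Compose $v\mapsto v_\tau(e)$ with a Jacquet functional on $|\cdot|^{-y}D_j$ and a functional on the other Levi factor. This gives a non-zero distribution $T$ on $\Gr\times\Gr$. It is annihilated by all the minors $\mathsf p$ in either variable, so it is supported on
\[
\Sigma=\{(E,E'):E\cap\RR^2\neq0,\ E'\cap\RR^2\neq0\}.
\]
It transforms by a character $\vartheta$ of $\fb=\RR E_{11}+\RR E_{22}+\RR E_{12}+\fu$, with $\vartheta(E_{11}),\vartheta(E_{22})\in x+\frac12\ZZ$.

For each $z=(E,E')\in\Sigma$ there is a projection $H_z\in\fb$ preserving $E$ and $E'$.
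\begin{itemize}
\item If $E\cap E'\cap\RR^2$ contains a line, take a projection onto this line. Then $(H_zF)(z)=(n-s-t)F(z)$ for every section $F$.
\item Otherwise $\RR^2=(E\cap\RR^2)\oplus(E'\cap\RR^2)$. Take a projection onto $\RR^2$ whose first component kills $E'$ and whose second kills $E$. Then $(H_zF)(z)=0$.
\end{itemize}
In both cases $\vartheta(H_z)$ differs from this eigenvalue by an element of $2x+\frac12\ZZ$.

We conclude by Bruhat's argument. Stratify $\Sigma$ by the relative position of $E\cap\RR^2$, $E'\cap\RR^2$ and $\RR e_1$. The strata are smooth and $\fb$-invariant. Take a stratum $\Sigma_0$ of maximal dimension that meets the support of $T$. Locally on $\Sigma_0$ we can choose $H_z=\sum h_i(z)B_i$, with a basis $B_i$ of $\fb$ and smooth functions $h_i$. Extend the $h_i$ to a neighborhood. Then $T$ annihilates the image of
\[
F\mapsto\sum_i(B_i-\vartheta(B_i))(h_iF).
\]
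This operator preserves the order of vanishing along $\Sigma_0$, and acts on the graded pieces by bundle maps. Their eigenvalues lie in $-2x+\frac12\ZZ$: the weights of $H_z$ on the tangent space are integers, and $\sum B_ih_i$ is, up to sign, its trace on $T_z\Sigma_0$. So the operator is invertible on jets of any finite order along $\Sigma_0$. Hence $T$ vanishes there, a contradiction.

\emph{Step 3: identification of $\cW$.}
We now have $\cW=(c(x)\times\Theta_+)\oplus(\sgn c(x)\times\Theta_-)$ with tempered $\Theta_\pm$. Let $b_r=\diag(r,1,\dots,1,r^{-1})$, and let $w$ interchange the basis vectors $e_1$ and $e_{2n}$. Consider
\[
\beta(v,v')=\lim_{r\to0}r^{2x+1-2n}\langle wb_rv,v'\rangle .
\]
Where it exists, this form is Hermitian, because $wb_r$ is an involution. It is also invariant under the middle factor $G_{2n-2}$. We compute it in two ways.

Let $f\in J(-s,0)$, and let $f_1$ be its restriction to the subspaces $E$ with $e_1\in E\subseteq e_{2n}^\perp$. The map $f\mapsto f_1$ has image $c(\frac12-s)[n-1]^\infty$. Let $X_1$ be the component of the Pl\"ucker vector of $X$ in $e_1\wedge\bigwedge^{n-1}\RR^{2n-2}$. Then $r^{2s-n}f(b_r^{-1}X)\to f_1(X_1)$, with the bound $C|X_1|^{2s-n}$.

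This bound is integrable on $\Gr$ because $s>0$. Indeed, $|X_1|$ is a product of two independent lengths of projections of a unit vector to an $n$-dimensional subspace. So $\lim r^{2s-n}\langle wb_rf,f'\rangle$ exists and depends only on $f_1$ and, by symmetry, on $f_1'$. It is positive on the spherical vector. By irreducibility it is a positive multiple of $\langle f_1,f_1'\rangle$.

Thus $\beta$ exists and is positive semidefinite on $\cD$. The associated Hilbert space is
\[
c(\tfrac12-s)[n-1]\otimes c(\tfrac12-t)[n-1]\simeq\Sh_1^{(n-1)},
\]
by Proposition~\ref{prop:compare}, as the two parameters have sum less than $\frac12$. Moreover $\beta(\epsilon v,v')=\beta(v,v')$ for $\epsilon=\diag(-1,1,\dots,1)$.

On the other hand, $\varphi_\Lambda(b_r)=O(r^{2n-1-2x})$ by Langlands' limit formula. By Lemma~\ref{lem:cowling}, $\beta$ therefore exists and is continuous on $\cV^\infty$, and it is the integral of the corresponding forms $\beta_\tau$. These vanish for tempered $\tau$. In case (a), write $\tau=\chi|\cdot|^{-x}\times\tau_0\times\chi|\cdot|^x$. Langlands' formula shows that $\beta_\tau\neq0$, and that $\beta_\tau(v,v')$ depends on $v$ only through $v(e)$. By symmetry and Schur's lemma,
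\[
\beta_\tau(v,v')=b(\tau)\langle v(e),v'(e)\rangle,\qquad b(\tau)\neq0 .
\]
Applying spectral projections, positivity gives $b(\tau)>0$, and invariance under $\epsilon$ gives $\Theta_-=0$. The map $v\mapsto(b(\tau)^{1/2}v_\tau(e))_\tau$ is then an isometry from $(\cV^\infty,\beta)$ to $\Theta_+$. Its image is stable under spectral projections and dense in almost every fiber, so it is dense. Hence $\Theta_+\simeq\Sh_1^{(n-1)}$.
\end{proof}

This completes the proof of Theorem~\ref{thm:C}.

\section{Trilinear integrals}

In this section we finish the proof of Theorem~\ref{thm:B}, whose assumptions we keep.

\subsection{A formula for the multiplicities}

For a tempered representation $\tau$ with central character $\omega$, put $\Pi=\pi\otimes\pi'\otimes\tau^\vee$. By Lemma~\ref{lem:decay}, the integral
\[
I_\tau(F,F')=\int_{G/Z}\langle\Pi(g)F,F'\rangle\,dg
\]
converges absolutely when $F\in\Pi$ and $F'\in\Pi^\vee$ are smooth for $G^3$. The next lemma is standard (see \cite[Section~6.2]{SV17}). It uses only the estimate of Lemma~\ref{lem:decay}.

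\begin{lemma}\label{lem:multiplicity}
The spectral measure of $\pi\otimes\pi'$ is absolutely continuous with respect to Plancherel measure. The multiplicity of almost every $\tau$ is the rank of $I_\tau$.
\end{lemma}

\begin{proof}
The matrix coefficients of $\pi^\infty\otimes\pi'^\infty$ lie in Harish-Chandra's Schwartz space modulo $Z$. Plancherel inversion at $e$ writes the inner product as an integral of invariant semidefinite forms, namely the traces of $I_\tau$ over the factor $\tau^\vee$. The completion for the form at $\tau$ is $\operatorname{rank}(I_\tau)\cdot\tau$. The resulting isometry into the direct integral is onto, since it has dense image in each fiber and the fibers are pairwise disjoint.
\end{proof}

\subsection{Infinite multiplicities}

Fix a family $\tau_\nu=|\cdot|^{i\nu_1}\delta_1\times\cdots\times|\cdot|^{i\nu_h}\delta_h$, where each $\delta_i$ is a unitary character or a discrete series representation of $G_2$. The parameter $\nu$ runs through the space $\fa$ of traceless diagonal matrices that are scalar on the $h$ blocks. Countably many such families exhaust the tempered dual with central character $\omega$. On each of them Plancherel measure is equivalent to Lebesgue measure.

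By (J1) and induction in stages, $\Pi$ is a quotient of the space of sections of a line bundle $L_\nu$ on
\[
Y=X_1\times X_2\times X_3,
\]
where the $X_i$ are flag manifolds of types $\lambda$, $\mu$ and $(1^N)$.

A \emph{Speh factor} $b$ is a twist of some $D_p[k]$ that occurs in $\pi$, $\pi'$ or $\tau_\nu^\vee$. A block with $d=4$ contributes two of them. Each Speh factor determines a subquotient $B$ of dimension $2k$ of one of the flags, with a middle subspace $W\subset B$. Forgetting $W$ is a fibration of $Y$ with fiber $\Gr(k,2k)$. Let $\mathsf D_b$ be the operator $\det(\partial)^p$ along the fibers. By (J1), $\Pi^\vee$ contains the image of the equivariant differential operator $\mathsf D=\prod_b\mathsf D_b$.

Put $c=\dim Y-\dim G/Z$, so that
\begin{equation}\label{eq:c}
2c=N^2-N+2-\sum\lambda_i^2-\sum\mu_i^2 .
\end{equation}

\begin{lemma}
The group $G/Z$ acts freely and properly on a dense Zariski open subset $Y^\circ\subseteq Y$. In particular $c\geq0$.
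\end{lemma}

\begin{proof}
Let $F$ be the positive $\mathrm O(N)^3$-invariant half-density on $Y$. By Lemma~\ref{lem:decay}, $\int_{G/Z}\langle gF,F\rangle\,dg$ is finite. So $\int_{G/Z}(gF)(y)\,dg$ is finite for almost all $y$, which forces the stabilizer of $y$ to be compact modulo $Z$. This stabilizer is the unit group of an algebra of triangular matrices, so it equals $Z$. That condition is Zariski open. By Rosenlicht's theorem, a smaller invariant open set is a principal bundle.
\end{proof}

By Simpson \cite{Sim92} (see also \cite{MWZ99}), the reduced pairs with $c=0$ and $N\geq3$ are exactly those in Theorem~\ref{thm:B}(1)--(3).

For $\nu\in\fa$ let $Z_\nu$ be the set of $(y,\xi_1,\xi_2,\xi_3)\in Y^\circ\times\gl_N^3$ with $\xi_1+\xi_2+\xi_3=0$ and the following property. Each $\xi_i$ preserves the $i$-th flag, and acts on its graded pieces by $0$ for $i=1,2$ and by $\nu$ for $i=3$. If a Speh factor $b$ belongs to the $i$-th flag, then $\xi_i$ minus its eigenvalue on $B$ induces a map $\xi_b:B/W\to W$.

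\begin{proposition}\label{prop:symbol}
If $c>0$ and $\nu$ is generic, then $\det\xi_b$ does not vanish identically on $Z_\nu$.
\end{proposition}

The proof is purely algebraic and is given in Appendix~\ref{app}.

\begin{proposition}\label{prop:infinite}
If $c>0$, then $\pi\otimes\pi'\simeq\infty\cdot\Wh_\omega$.
\end{proposition}

\begin{proof}
For sections $F,F'$ with compact support in $Y^\circ$ we have
\[
I_{\tau_\nu}(F,\mathsf DF')=\langle\mathsf D^\intercal F^\natural,F'\rangle,\qquad F^\natural=\int_{G/Z}gF\,dg .
\]
Here $\mathsf D^\intercal$ is the transpose of $\mathsf D$. The section $F^\natural$ runs through all compactly supported sections on the $c$-dimensional manifold $Y^\circ/G$. So $I_{\tau_\nu}$ has infinite rank as soon as $\mathsf D^\intercal$ induces a non-zero differential operator on this manifold. On a connected chart, a product of non-zero differential operators with analytic coefficients is non-zero. It therefore suffices to treat each $\mathsf D_b^\intercal$.

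Trivialize the twist by $\nu$ with the $\mathrm O(N)$-invariant section on $X_3$. Then $\mathsf D_b^\intercal$ does not depend on $\nu$. Over a chart of $Y^\circ/G$, the invariant sections at $\nu$ are $e^{i\phi_\nu}$ times those at $0$, where $\phi_\nu$ is real and linear in $\nu$. As $\phi$ runs through the invariant real functions, the covectors $d(\phi+\phi_\nu)$ run through $Z_\nu$, up to the sign of $\nu$.

Take a non-vanishing invariant section $F_0$ at $\nu=0$. The expression
\[
e^{-iR(\phi+\phi_\nu)}\,\mathsf D_b^\intercal\big(e^{iR(\phi+\phi_\nu)}F_0\big)
\]
is a polynomial in $R$. Its coefficient of $R^{kp}$ is a non-zero multiple of $(\det\xi_b)^pF_0$. By Proposition~\ref{prop:symbol} this is non-zero for suitable $\nu$ and $\phi$. So the induced operator is non-zero at the parameter $R\nu$ for large $R$. Its coefficients are polynomial in the parameter, so it is non-zero for almost all parameters. Now apply Lemma~\ref{lem:multiplicity}.
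\end{proof}

\subsection{The two sporadic cases}

\begin{proposition}\label{prop:sporadic}
Statements (2) and (3) of Theorem~\ref{thm:B} hold.
\end{proposition}

\begin{proof}
In both cases one factor is induced from $P_{N-2,2}$. By \eqref{eq:cut} with $k=m=2$, we may replace a block $\sigma_1[2]$ with $d=2$ in the other factor by $\omega_{\sigma_1}[2]\times1[2]$.

Then $\pi$, $\pi'$ and $\tau=\prod\delta_i$ are unitarily induced from the three factors of
\[
Y_0=\Gr(2,4)^3\qquad\text{or}\qquad Y_0=\Gr(4,6)\times(G_6/P_{2,2,2})^2 .
\]
The group $G$ has an open dense orbit on $Y_0$, whose stabilizer is a diagonally embedded $G_2$. This stabilizer acts on the fiber by a twist of $\sigma\otimes\delta_1^\vee\otimes\delta_2^\vee$, respectively of $\delta_1^\vee\otimes\delta_2^\vee\otimes\delta_3^\vee$. Let $I^{(2)}$ be the trilinear integral for this triple of representations of $G_2$. Then
\[
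I_\tau(F,F')=\int_{G/G_2}\int_{G/G_2}I^{(2)}(F(g),F'(g'))\,dg\,dg' .
\]
Fubini's theorem applies, because bounding the matrix coefficients of the fibers by spherical functions gives the majorant $\varphi_{\Lambda(\pi)}\varphi_{\Lambda(\pi')}\Xi$.

The tensor product of the first two representations of $G_2$ has matrix coefficients $O(\Xi^{1+\epsilon})$, since one of them is tempered. So Lemma~\ref{lem:multiplicity} and Theorem~\ref{thm:C} for $n=1$ apply. They show that $I^{(2)}$ has rank $0$ for balanced triples and rank $1$ for almost all others. By the displayed formula, $I_\tau$ has the same rank.
\end{proof}

This completes the proof of Theorem~\ref{thm:B}.

\begin{corollary}
Let $\pi,\pi'$ be infinite-dimensional irreducible unitary representations of $G_N$. Then $\pi\otimes\pi'$ is either multiplicity free or of uniform infinite multiplicity. It has an irreducible subrepresentation if and only if both members of the associated reduced pair have type $(n,n)$ for some $n$. In that case it has infinitely many.
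\end{corollary}

\begin{proof}
The first statement is read off from the three theorems. For $N\geq3$, Plancherel measure with fixed central character has no atoms. In Theorem~\ref{thm:C}, all representations \eqref{eq:Sh} with $r=n$ and large parameters occur discretely.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:symbol}}\label{app}

The statement is algebraic, so we work over $\CC$. Since the stabilizers on $Y^\circ$ are scalar, $Z_\nu$ is an affine bundle over $Y^\circ$, of total dimension $2\dim Y-N^2+1$. Suppose that $\xi_b$ has generic corank $j\geq1$ on $Z_\nu$. We derive a contradiction in three steps. The last one is modeled on the dimension counts of Crawley-Boevey \cite{CB01}.

\subsection*{Step 1}

We construct an endomorphism of the generic triple. The variety $Z_\nu$ is an open part of the zero fiber of the moment map on a twisted cotangent bundle $M$ of $Y$. So the symplectic orthogonal of its tangent space is the tangent space to the orbit.

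Let $M_j\subseteq M$ be the smooth stratum on which $\xi_b$ has corank $j$. Locally, $M$ is a symplectic product with a factor $T^*\Gr(k,2k)$, and $\xi_b$ is the fiber coordinate of that factor. Hence the symplectic orthogonal of $TM_j$ consists of the vectors that move $W$ between the image and the kernel of $\xi_b$ in $B$, while fixing the $\xi_i$ and all other subspaces.

At a generic point we have $TZ_\nu\subseteq TM_j$, so these vectors are tangent to the orbit. Thus there is a non-scalar $e\in\gl_N$ that commutes with the $\xi_i$ and preserves all members of the three flags other than $W$.

\subsection*{Step 2}

Let $E$ be a proper non-zero subspace invariant under the $\xi_i$. Since $\xi_1$ and $\xi_2$ are nilpotent, $\tr(\xi_3|_E)=0$. For generic $\nu$ this is only possible if all blocks of $\tau_\nu$ have size two and $E$ meets each generalized eigenspace of $\xi_3$ in a line. Any eigenspace of $e$ is such a subspace. So $N=2n\geq4$ and $\dim E=n$, and the triples induced on $E$ and $\CC^N/E$ are irreducible.

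Choose a block of $\tau_\nu$ different from $b$. Let $F$ be the odd-dimensional member of the third flag that splits this block. It is $e$-stable, and it meets the corresponding generalized eigenspace of $\xi_3$ in a line. Let $E$ be the eigenspace of $e$ containing this line. Then
\begin{equation}\label{eq:unbalanced}
\dim(F\cap E)>\dim(F+E)/E .
\end{equation}

\subsection*{Step 3}

We count the points of $Z_\nu$ that admit such a subspace. Fix $E$. Let $P$ be its stabilizer, $\fp$ the Lie algebra of $P$, and $\fu$ the nilradical of $\fp$. Let $\fp_i$ be the parabolic subalgebra of the $i$-th flag and $\fn_i$ its nilradical.

Fix a $P$-orbit in each $X_i$. Let $r_{ia}$ and $s_{ia}$ be the dimensions of the graded pieces of the induced flags on $E$ and on $\CC^N/E$. Let $\mathcal X$ be the smooth variety of flags in these orbits together with matrices $\xi_i\in\fp$ as in the definition of $Z_\nu$, but without the condition on the sum.

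The orbit in $X_i$ has codimension $\sum_{a<a'}r_{ia}s_{ia'}$, and $\fn_i\cap\fp$ has codimension $\sum_{a>a'}r_{ia}s_{ia'}$ in $\fn_i$. Therefore
\[
\dim\mathcal X=2\dim Y-3n^2+\Gamma,\qquad\Gamma=\sum_{i=1,2}\sum_ar_{ia}s_{ia}.
\]

Consider the sum map $\mathcal X\to\fp$ at a point as in Step~2. The image of its differential contains each $\fn_i\cap\fp$ and each $[\fp,\xi_i]$. So a matrix $A$ orthogonal to this image satisfies $A\in\fp_i+\fu$ and $[\xi_i,A]\in\fu$.

The map $E\to\CC^N/E$ induced by $A$ then intertwines the two irreducible triples, and sends $F\cap E$ into $(F+E)/E$. By \eqref{eq:unbalanced} it is not injective, so it is zero. Hence $A\in\fp$, and by Schur's lemma $A$ acts by scalars on $E$ and on $\CC^N/E$. The differential therefore has rank at least $\dim\fp-2=3n^2-2$.

Letting $E$ vary adds $n^2$ dimensions, and there are only finitely many choices of orbits. For one of them we must have
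\[
2\dim Y-4n^2+1=\dim Z_\nu\leq n^2+\dim\mathcal X-(3n^2-2),
\]
that is, $\Gamma\geq n^2-1$. Let $o$ be the total number of odd parts of $\lambda$ and $\mu$. Since $4rs=(r+s)^2-(r-s)^2$, we have $4\Gamma\leq\sum\lambda_i^2+\sum\mu_i^2-o$. Together with \eqref{eq:c} this gives
\[
2c+N+o\leq6 .
\]
As $c\geq1$ and $N\geq4$, we get $N=4$ and $o=0$. Then $\lambda=\mu=(2,2)$, which was excluded.\qed

\begin{remark}
For $c=0$ and $N\geq4$ the last inequality has exactly two solutions. They are the two sporadic cases of Theorem~\ref{thm:B}, in which triangle inequalities appear.
\end{remark}

\end{document}
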